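# Superscars in Generic Triangular Billiards

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that superscarred eigenfunctions exist in a set of triangular billiards of positive measure, and hence in triangles with all angles irrational with respect to $\pi$. The result holds for almost every member of an explicit open set of acute triangles. For a density-one set of integers $m$ there is a Dirichlet eigenfunction of energy $(2\pi m/L)^2+O(1)$ whose entire mass concentrates, as $m\to\infty$, on the channel of orbits of period $L$ around the Fagnano orbit. The channel can occupy an arbitrarily small part of the table. The proof rests on a fifth-order Rellich identity, which expresses the velocity of a level under a suitable deformation as a positive localization measure of its eigenfunction.

## I. Introduction

The ergodic properties of a classical billiard constrain most of its quantum states. For chaotic dynamics, the quantum chaos conjecture [2] predicts random matrix level statistics. For ergodic dynamics, a density-one sequence of eigenfunctions becomes uniformly distributed [3]. Neither statement describes the remaining states.

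Triangles test these ideas in the absence of exponential instability. Lozej, Casati and Prosen [1] studied *generic* triangles, with all angles irrational multiples of $\pi$, as well as triangles with one rational angle. They found statistics of the Gaussian orthogonal ensemble (GOE) in their most irrational example and deviations in the others. They attributed the deviations to scarred or superscarred states, and left open whether these survive in the semiclassical limit. Recent preprints [4], which we do not use, prove ergodicity and weak mixing for every irrational triangle. Such states can therefore only be exceptional.

Superscars were proposed by Bogomolny and Schmit [5], who argued that corner diffraction confines waves to channels of parallel periodic orbits. For polygons, rigorous work gives equidistribution in position of almost all states in the rational case [6], lower bounds on the mass near the corners [7], and superscarred quasimodes [8]. True superscarred eigenfunctions are known for point scatterers [9].

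The closest results concern the stadium. Hassell [10] disproved quantum unique ergodicity for almost every stadium by following levels under a deformation; see also [11]. Li and Zworski [12] obtained full concentration on the bouncing ball orbits for almost every stretched stadium. Those deformations preserve the bouncing ball period and move every level in the same direction. In a triangle, a periodic orbit meets all three sides, so a deformation that preserves its period has no evident monotonicity. Moreover, the edge of the channel runs into a diffracting corner.

We consider the Helmholtz problem
$$(\Delta+k^2)\psi=0,\qquad \psi|_{\partial T}=0,\qquad E=k^2, \tag{1}$$
in an acute triangle $T$. The Fagnano orbit joins the feet of the altitudes. It is surrounded by a channel of parallel orbits of period $L$, equal to twice its length. Let $\mathcal C$ be the closure of this channel in phase space, with both orientations. In Sec. II A we define *admissible* shapes by finitely many linear equations and inequalities.

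**Theorem.** *The admissible shapes form an open set. It contains the triangle with angles $30^\circ,70^\circ,80^\circ$, and all acute triangles sufficiently close to any right triangle whose smallest angle lies in $(\pi/8,\pi/6)$.*

*For almost every admissible triangle there are a constant $R$, a density-one set of integers $m$, and normalized eigenfunctions $\psi_m$ with*
$$|E_m-(2\pi m/L)^2|\le R,$$
*such that every semiclassical measure of the sequence $\psi_m$ is supported in $\mathcal C$. In particular, the mass of $\psi_m$ outside any neighbourhood of the channel tends to zero.*

To our knowledge this is the first proof of superscars for a set of triangles of positive measure. It establishes, for generic triangles, the scarring mechanism proposed in [1]. It does not prove or disprove GOE statistics in the bulk of the spectrum.

Section II treats the motion of the levels under a deformation. Section III identifies the slowly moving levels with superscars and shows that they exist. Section IV discusses the scope of the result.

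## II. Spectral statistics

We need the statistics of level velocities and of level crossings along a one-parameter family of triangles. All constants and $o(1)$ terms are uniform for triangles near a given admissible one, and $k\to\infty$.

### A. The channel and its deformation

Identify the plane with $\mathbb C$. Let $T$ be acute and scalene, with vertices $v_i$, angles $A_i$ and opposite sides $S_i$, where $A_3$ is the largest angle. Let $\tau_i$ be the counterclockwise unit tangent of $S_i$, $n_i$ its outer normal, and $u$ arclength. For a direction $\omega=e^{i\theta}$ put
$$D_i(\omega)=(\omega\cdot\tau_i)^2-\cos^2A_i,\qquad c_i=\cos2A_i .$$
The Fagnano orbit meets $S_i$ at the angle $A_i$. Thus $D_i$ vanishes exactly on the directions of the two segments of the orbit that touch $S_i$. The third segment makes the angle $|A_j-A_l|$ with $S_i$, which is neither $0$ nor $A_i$.

Unfolding along the orbit gives a corridor of triangles $T^1,\dots,T^6$, with $T^p$ lying between the crossed sides $\Sigma_{p-1}$ and $\Sigma_p$. We call the third side of $T^p$ *outer*. Choose coordinates $(s,y)$ in which the unfolded orbit is the $y$ axis. Then $\Sigma_6=\Sigma_0+Le_y$, and $T^{p+3}$ is a glide reflection of $T^p$.

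The images of $v_i$ lie at distance $2r_T\sin A_1\sin A_2\sin A_3\cot A_i$ from the axis, where $r_T$ is the circumradius. The channel is therefore the strip $|s|<\ell$, where $\ell$ is this distance for $i=3$. Each edge of the strip meets one image of $v_3$ per period, and no other vertex. Since $L=4|T|/r_T$, the folded strip covers at most the fraction $8\sin A_1\sin A_2\cos A_3$ of $T$.

For $a,b\in\mathbb C$ define affine weights $\rho_i(x)=\operatorname{Im}[(a\bar x+b)\tau_i^5]$ on the sides. Consider the linear system for $a,b,a',b'$,
$$\operatorname{Im}[(a'\bar x-ax+b')\tau_i^3]=-(1+4c_i)\rho_i(x),\qquad x\in S_i,\quad i=1,2,3. \tag{2}$$
An acute scalene shape is **admissible** if, for some triangle of this shape, (2) has a solution with all $\rho_i>0$ on the closed sides, and
$$K=\sum_i(1+4c_i)\sin(3A_i)\,\tau_i^5\ne0 .$$

**Lemma 1.** *Admissibility is an open condition, and the solution can be chosen locally analytic in $T$. The triangles listed in the Theorem are admissible.*

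*Proof.* Every triangle satisfies $\sum_i\sin(nA_i)\tau_i^n=0$ for each integer $n$. Differentiating (2) along the sides gives
$$\operatorname{Im}(a'\tau_i^2)=-4c_i\operatorname{Im}(a\tau_i^4).$$
By the relations for $n=2,4$, these three equations are compatible and determine $a'$. The three remaining equations for $b'$ have one compatibility condition, $\mathcal L(a,b)=0$, given by the relation for $n=3$. Here $\mathcal L$ is real-linear, analytic in $T$, and $\mathcal L(0,b)=\operatorname{Im}(bK)$. If $K\ne0$, a solution can be continued analytically by adjusting $b$, and positivity persists.

This argument also applies at the right triangle with vertices $0$, $1/\sin\alpha$, $i/\cos\alpha$. There $K=2e^{-i\alpha}(1-\cos4\alpha)$, and substitution shows that (2) is solved by
$$a=i\sin2\alpha,\qquad b=ie^{3i\alpha},\qquad a'=4ie^{-2i\alpha}\sin2\alpha,$$
$$b'=-(1+4\cos2\alpha)\sin3\alpha-i(1-4\cos2\alpha)\cos3\alpha .$$
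The weights on the horizontal leg, the vertical leg and the hypotenuse are
$$\cos3\alpha+|x|\sin2\alpha,\qquad \sin3\alpha-|x|\sin2\alpha,\qquad -\cos4\alpha\,(\cos2\alpha+u\sin2\alpha).$$
Here $u\in[-\tan\alpha,\cot\alpha]$ is measured from the foot of the altitude towards the angle $\alpha$. The minima are $\cos3\alpha$, $(1-4\sin^2\alpha)\sin\alpha$ and $-(1-4\sin^2\alpha)\cos4\alpha$. All three are positive for $\pi/8<\alpha<\pi/6$.

For the vertices $0$, $2$, $e^{4\pi i/9}/\sin(7\pi/18)$, the condition $\mathcal L=0$ reads, to three decimals,
$$2.759\operatorname{Re}a+3.100\operatorname{Im}a+0.847\operatorname{Re}b-0.927\operatorname{Im}b=0 .$$
Take $b=-1+i/2$ and $\operatorname{Im}a=1/3$, so that $\operatorname{Re}a\approx0.101$. The weights at the ends of the three sides are approximately $(0.50,1.17)$, $(0.61,0.079)$ and $(0.057,0.26)$. ∎

The purpose of (2) is to construct the function
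$$\mathcal G(x,\omega)=-\tfrac1{16}\operatorname{Re}\big[(\bar x\omega-x\bar\omega)(a\omega^4+a'\omega^2)+b\omega^5+b'\omega^3\big],$$
which is constant along free flights. For $\omega=\tau_ie^{i\phi}$ we have $\omega\cdot n_i=-\sin\phi$ and
$$16D_i^2\sin\phi=\sin5\phi-(1+4c_i)\sin3\phi+(2+4c_i+4c_i^2)\sin\phi .$$
Let $\omega^*$ be the mirror image of $\omega$ in $S_i$. Comparing harmonics with the help of (2) gives
$$\mathcal G(x,\omega)-\mathcal G(x,\omega^*)=2(\omega\cdot n_i)\big[w_i(x)-\rho_i(x)D_i(\omega)^2\big], \tag{3}$$
where $16w_i=(2+4c_i+4c_i^2)\rho_i+\operatorname{Im}(a'x\tau_i)$ is affine on $S_i$. In the language of ergodic optimization [13], $\mathcal G$ is a subaction for the Fagnano orbit. We drop the index $i$ when the side is understood.

Move each side inward with normal velocity $w_i$. This defines a local analytic flow $T_t$ on the space of triangles. The jumps (3) sum to zero along the Fagnano orbit, where $D=0$. By the first variation of length, **$L$ is constant in $t$**.

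Analytic perturbation theory [14] gives branches $E_j(t)$ with real orthonormal eigenfunctions $\psi_j(t)$. They satisfy $|\dot E_j|\lesssim E_j$ and Hadamard's formula
$$\int_{\partial T}w\,\partial_n\psi_i\,\partial_n\psi_j\,du=\dot E_j\,\delta_{ij}\qquad\text{whenever }E_i=E_j. \tag{4}$$

### B. Boundary functions

Let $\psi$ be a real normalized eigenfunction, $h=1/k$, and $g=h\partial_n\psi$. Rellich's identity $\int(x\cdot n)g^2du=2$ [15] gives $\|g\|\asymp1$.

Let $\chi$ be a rescaled smooth cutoff, equal to $0$ within distance $h$ of the vertices and to $1$ beyond distance $2h$. On $S_i$ put $\mathcal D=-h^2\partial_u^2-\cos^2A_i$, an operator with symbol $D_i$. Define
$$z=\mathcal D(\chi g),\qquad \Lambda^2=\int_{\partial T}\rho z^2du,\qquad q^2=k\sum_i\int_{|x-v_i|<4h}\psi^2dx .$$
The number $\Lambda$ is our localization measure, and $q$ is the corner amplitude.

We use two consequences of elliptic regularity [14].

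- After rescaling lengths by $k$, the number $q$ bounds the $H^2$ norm of $k^{-1/2}\psi$ within distance $3h$ of a vertex. It also bounds all derivatives at distances between $h/2$ and $3h$. In particular $\|(1-\chi)g\|\lesssim q$.
- Outside the discs of radius $h/2$ about the vertices, each $(h\nabla)^p\psi$ has $L^2$ norm $O(k^{1/2})$ on lines parallel to a side. Interpolation with $\|g\|\lesssim1$ gives
$$\|(h\partial_u)^p(\chi g)\|\lesssim k^\varepsilon\qquad\text{for all }p\text{ and }\varepsilon>0. \tag{5}$$
The same bound holds for a slightly larger cutoff.

For any real $g\in L^2(\partial T)$ set
$$F_i(\theta)=k^{1/2}\int_{S_i}g\,e^{-ikx\cdot\omega}du .$$
Plancherel's theorem gives $\int|F_i|^2|\omega\cdot n_i|d\theta\le4\pi\|g\|^2$. We call $g$ **tame with bound $M$** if

- (a) $\int D_i^2|F_i|^2|\omega\cdot n_i|\,d\theta\le M^2$ for each $i$;
- (b) $\|g\|\le k^{3/10}M$;
- (c) $\|F_1+F_2+F_3\|_{L^2(J)}\le C_Jk^{-1/10}M$ for every compact set $J$ of directions not parallel to a side.

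For an eigenfunction, Green's formula gives $F_1+F_2+F_3=0$. Its boundary function is therefore tame with
$$M=C(\Lambda+q+k^{-3/10}). \tag{6}$$

Transfer a tame $g$ to the corridor by odd reflections. Let $Y_p(\theta)$ be the corresponding transform on $\Sigma_p$, with the normal pointing towards increasing $y$ and $\theta$ measured from $e_y$. On the outer sides $D\ne0$ near $e_y$, so their transforms are $O(M)$ there by (a). Apply (c) in each $T^p$ and use $Y_6=e^{-ikL\cos\theta}Y_0$. In $L^2$ of a fixed neighbourhood of $\theta=0$ we obtain
$$Y_p-Y_0=O(M),\qquad (1-e^{-ikL\cos\theta})Y_0=O(M). \tag{7}$$
Near any zero of $D_i$, the function $F_i$ is such a $Y_0$ up to sign, for a suitable start and orientation of the corridor.

We also need the set $Z(\theta_1,d)=\{|\theta|\le\theta_1:|1-e^{ikL\cos\theta}|\le d\}$. Since $kL(1-\cos\theta)\asymp k\theta^2$, summing over the periods of this phase gives
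$$|Z(\theta_1,d)|\lesssim(hd)^{1/2}+d\,\theta_1\qquad(\theta_1\ge h^{1/2}). \tag{8}$$

### C. Corner amplitudes

The next lemma says that a tame wave cannot focus on a corner. Its last step is a recurrence argument in the spirit of Sogge and Zelditch [16].

**Lemma 2.** *If $g$ is tame with bound $M$, then uniformly for $\zeta$ in a bounded subset of $C^\infty(S_i)$,*
$$\int_{S_i}\zeta(x)\,e^{ik|x-v_i|}g\,du=o(M).$$

*Proof.* Write $v=v_i$. By stationary phase the integral equals
$$\int F_i(\theta)e^{ikv\cdot\omega}\tilde\zeta(\theta)\,d\theta+O(h\|g\|).$$
Here $\tilde\zeta$ is bounded in $C^\infty$ and supported in a fixed arc of directions transversal to $S_i$, close to those pointing from $S_i$ to $v$. Fix a small $\theta_0$ and put $\theta_1=h^{12/25}$. Split $\tilde\zeta$ smoothly according to the distance to the zeros of $D_i$. Near a zero choose the corridor with $T^1=T$ and $\Sigma_0=S_i$.

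*Distances below $2\theta_1$.* Use (7), (8) with $d=h^{11/50}$, and Cauchy–Schwarz on $Z=Z(2\theta_1,d)$ and on its complement:
$$\int_{|\theta|\le2\theta_1}|Y_0|\,d\theta\lesssim|Z|^{1/2}\|g\|+\theta_1^{1/2}M/d\lesssim(h^{1/200}+h^{1/50})M .$$

*Distances between $\theta_1$ and $2\theta_0$.* Treat the two signs of $\theta$ separately. By (7), replacing $Y_0$ by $e^{\pm ikL\cos\theta}Y_1$ costs $O(\theta_0^{1/2}M)$, for either choice of sign. The phase becomes $k(v\pm Le_y-x)\cdot\omega$ with $x\in\Sigma_1$.

The vertex $v$ is an endpoint of $\Sigma_1$, and $\Sigma_1$ is transversal to $e_y$. Hence $\partial_\theta[(v-x)\cdot\omega]$ has one sign on $\Sigma_1$. Choose $\pm$ so that the remaining term $\mp L\sin\theta$ has the same sign. The derivative of the phase is then $\gtrsim k|\theta|$. On a dyadic interval each integration by parts gains $(k\theta^2)^{-1}\le h^{1/25}$, so the integral is $O(h^\infty\|g\|)$.

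*Distances above $\theta_0$.* Normalize $M=1$ and take any sequence with $k\to\infty$ and convergent triangles. By (a) we may assume that $F_ie^{ikv\cdot\omega}$ converges weakly to some $f$ in $L^2$ of this region. Since the functions $\tilde\zeta$ form a precompact set, it suffices to show that $f=0$.

Call a direction exceptional if it is a Fagnano direction or is parallel to a side. The cotangent bundle of the circle of directions is the space of oriented lines. Along a subsequence, each $F_j$ has a semiclassical measure $\mu_j$ [17] on the lines of nonexceptional direction. These measures have the following properties.

1. By nonstationary phase and (b), $\mu_j$ is carried by the lines that meet $S_j$.
2. Hence, by (c), $\mu_j=\mu_l$ on the lines that cross the interiors of $S_j$ and $S_l$.
3. The definition of $F_j$ makes $\mu_j$ invariant under reflection in $S_j$.
4. By (a), $\int V_j\,d\mu_j\le1$, where $V_j=D_j^2|\omega\cdot n_j|$.
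5. On the pencil of lines through $v$ we have $\mu_i\ge|f|^2d\theta$, because of the weak limit.

Follow backwards the trajectory that arrives at $v$ with direction $\theta$. For all but countably many $\theta$, it meets no other vertex and never has an exceptional direction. Let $V^{(p)}(\theta)$ be the value of $V_j$ at its $p$th reflection.

The pairs (side, line) obtained for different $p$ are distinct, because their forward continuation first meets a vertex after exactly $p$ flights. Properties 2–5 therefore give
$$\int|f(\theta)|^2\sum_pV^{(p)}(\theta)\,d\theta\le3 .$$

We claim that $V^{(p)}(\theta)$ cannot tend to zero. A nearly tangential reflection is adjacent to a reflection on some side $S_j$ at an angle close to $A_l$ with $l\ne j$. There $V_j$ is bounded below, since $T$ is scalene. So if $V^{(p)}\to0$, all late reflections occur near zeros of $D$. Reflection in $S_j$ permutes the zeros of $D_j$ and preserves angles. The distance from the direction to the Fagnano directions is thus eventually constant, hence zero. This was excluded.

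The sum therefore diverges almost everywhere, and $f=0$. Letting $\theta_0\to0$ completes the proof. ∎

To apply the lemma, use the outgoing Dirichlet Green function of the wedge at $v_i$. For $r<r'$ it is
$$\frac{i\pi}{A_i}\sum_{\nu\in(\pi/A_i)\mathbb N}J_\nu(kr)H^{(1)}_\nu(kr')\sin\nu\vartheta\,\sin\nu\vartheta' .$$
Green's formula on $T$ gives, for $|X|\le4$ in the wedge,
$$k^{-1/2}\psi(v_i+hX)=\int_{S_i}\zeta_X(x)\,e^{ik|x-v_i|}g\,du. \tag{9}$$
The amplitudes $\zeta_X$ are bounded in $C^\infty$, uniformly in $X$ and $k$, and depend smoothly on the triangle. Indeed, Hankel's integral bounds the $p$th $r'$ derivative of $(kr')^{1/2}e^{-ikr'}H^{(1)}_\nu(kr')$ by $C_p^\nu(1+\nu/kr')^\nu$. Since $|J_\nu(|X|)|\le2^\nu/\Gamma(\nu+1)$, the differentiated series converge uniformly.

Lemma 2 and (6) now give $q=o(\Lambda+q+k^{-3/10})$, that is,
$$q=o(\Lambda+k^{-3/10}). \tag{10}$$

### D. Level velocities

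We next prove a fifth-order, bilinear form of Rellich's identity. Boundary functions of different triangles are compared through the affine map between them.

**Lemma 3.** *Let $\psi$ and $\tilde\psi$ have the same energy $k^2$ in $T=T_t$ and in $T_{t+\delta}$. Put $\eta=k\delta$ and assume $|\eta|\le k^{-9/20}$. Then*
$$\int\rho z\tilde z\,du=O(q\tilde q+k^{-4/5})+\begin{cases}\int wg\tilde g\,du,&\delta=0,\\[2pt] \eta\int z\,B(\chi\tilde g)\,du,&\delta\ne0,\end{cases}$$
*where $B$ is a differential operator in $h\partial_u$ of fixed order, with coefficients smooth in $u$ and $t$.*

*Proof.* Write $\mathcal G=(x\times\omega)P_4(\omega)+P_5(\omega)$, with $P_4,P_5$ homogeneous polynomials of degrees 4 and 5. The operator
$$G=(x\times\nabla)P_4(-ih\nabla)+ikP_5(-ih\nabla)$$
commutes with $\Delta$ and multiplies $e^{ikx\cdot\omega}$ by $ik\mathcal G$.

Let $\delta\ne0$ and put $U=1-\delta G+\frac12\delta^2G^2$. Since $|\delta|\ll h$, odd reflection continues $\tilde\psi$ to $T\cap\operatorname{supp}\chi$. Green's formula gives
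$$-k\int_{\partial T}\chi^2g\,U\tilde\psi\,du=\int_T\psi\,[\Delta,\chi^2]U\tilde\psi\,dx. \tag{11}$$

The right side is $O(k|\eta|q\tilde q)$. For the part $U-1$ this follows from the corner estimates of Sec. II B. In the remaining part we may replace $\tilde\psi$, with the same error, by its affine pullback $\hat\psi$ to $T$. This function vanishes on $\partial T$, so Green's formula turns the integral into $\int(1-\chi^2)\psi(\Delta+k^2)\hat\psi$. Since $(\Delta+k^2)\hat\psi=O(\delta)\nabla^2\hat\psi$, the local $H^2$ bound finishes the estimate.

On the left side, a side of $T$ lies at the signed distance $\delta w+O(\delta^2)$ outside that of $T_{t+\delta}$. Expand in the normal variable to a high fixed order, and use (1) to exchange normal for tangential derivatives. Up to an $L^2$ remainder $O(k^{-2})$, this expresses $U\tilde\psi$ as a differential operator applied to $\tilde g$.

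We find its symbol by inserting a plane wave minus its mirror image, $e_+-e_-$, for which $\tilde g=2i(\omega\cdot n)e_\pm$ on the mirror. Let $\mathcal G_\pm$ be the values of $\mathcal G$ at the two directions. The displacement and the operator $U$ multiply $e_\pm$ by
$$\exp\big[i\eta(\pm w\,\omega\cdot n-\mathcal G_\pm)\big]+O(|\eta|^3+|\eta|h).$$
By (3), the exponent is
$$-\tfrac i2\eta(\mathcal G_++\mathcal G_-)\pm i\eta(\omega\cdot n)\rho D^2 .$$
Both the first-order and the second-order terms of the difference therefore contain $D^2$:
$$U\tilde\psi=\big[\eta\rho\,\mathcal D^2+\eta^2\mathcal D^2B_0+O(|\eta|^3+|\eta|h)\big]\tilde g .$$
Here $B_0$ and the error are differential operators in $h\partial_u$ of bounded order. Passing from normal projection to the affine identification shifts $u$ by $O(\delta)$, which only changes $B_0$.

Insert this in (11), divide by $k\eta$, and move one factor $\mathcal D$ onto $\chi g$. Commutators with $\chi$ cost $O(q\tilde q)$. By (5), all other errors are $O(k^\varepsilon(\eta^2+h))=O(k^{-4/5})$.

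For $\delta=0$ use $G$ in place of $U$. Then (3) gives $G\tilde\psi=k(w-\rho\mathcal D^2)\tilde g$ on the sides, and the right side of (11) is $O(k^2q\tilde q)$. ∎

Combining Lemma 3 with (4) and (10), we obtain for **every** admissible triangle the velocity law
$$\dot E/k^2=\Lambda^2+o(\Lambda^2+k^{-3/5}). \tag{12}$$

A *crossing* at the energy $k^2$ is a pair $(j,t)$ with $E_j(t)=k^2$. A *group* is a set of at most $N=k^{11/20}$ crossings at one energy whose parameters lie in an interval of length $k^{-29/20}$. We index its members by $j$ and pull their boundary functions back to one reference triangle in that interval. The following bound is a relative of boundary quasi-orthogonality [18], here for eigenfunctions of different domains.

**Lemma 4.** *In every group, $\|\sum_j\gamma_jz_j\|^2\lesssim\sum_j|\gamma_j|^2$ for all coefficients $\gamma_j$.*

*Proof.* Let $\Gamma^2$ be the norm of the matrix $\int\rho z_iz_j$. Put $Q^2=\sum q_j^2$ and $\eta_*=k^{-9/20}$.

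By Lemma 3 and (4), this matrix is the sum of three parts. The first is diagonal and bounded. The second has entries $O(q_iq_j+k^{-4/5})$. The third has entries $k(t_j-t_i)\int z_iB(\chi g_j)$. Measuring both parameters from the reference value writes the third part as a difference of two matrix products. By (5), each has norm $O(\eta_*\Gamma N^{1/2}k^\varepsilon)$. Hence
$$\Gamma^2\lesssim1+Q^2+Nk^{-4/5}+k^{-7/40+\varepsilon}\Gamma,\qquad\text{so}\qquad\Gamma\lesssim1+Q. \tag{13}$$

For a real unit vector $\gamma$, the function $g=\sum\gamma_jg_j$ is tame with $M=C(1+\Gamma+Q)$:

- Condition (a) follows by splitting each $g_j$ into $\chi g_j$ and $(1-\chi)g_j$.
- Condition (b) follows from $\|g\|\lesssim N^{1/2}=k^{11/40}$.
- For (c), each $g_j$ satisfies $\sum F_i=0$ on its own triangle. Passing to the reference triangle changes the phases by $O(\eta_*)$. Taylor expansion and Plancherel's theorem bound the resulting error by $O(\eta_*)$ in $L^2(J)$. The total error is $O(\eta_*N^{1/2})=O(k^{-7/40})$.

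Identify the wedges by keeping $|X|$ and the fraction of the opening angle fixed. Using the reference triangle in (9) then changes its value by $O(\eta_*)$ for each $j$. Apply Lemma 2 to all the combinations $g$. By duality,
$$\sum_j|k^{-1/2}\psi_j(v_i+hX)|^2\le o(M^2)+O(N\eta_*^2)$$
uniformly in $X$. Integration over $X$ gives $Q=o(1+\Gamma+Q)$. Together with (13), this proves $\Gamma\lesssim1$. ∎

### E. Level counting

Put $\kappa=2\pi m/L$, which does not depend on $t$. From now on $|k^2-\kappa^2|=O(1)$, and $t$ ranges over a fixed short interval. We adapt Hassell's count of crossings [10], allowing for the small negative velocities permitted by (12).

**Lemma 5.** *Let $\lambda(t)$ and $\dot\lambda(t)$ be bounded, and let $0<W\lesssim1$. Then*
$$\int\sum_j|\dot E_j-\dot\lambda|\,\mathbf 1\{|E_j-\kappa^2-\lambda|\le W\}\,dt\lesssim k^2W+k^{9/5}.$$

*Proof.* Without the absolute value, each branch contributes at most $2W$. By Weyl's law and $|\dot E_j|\lesssim E_j$, only $O(k^2)$ branches ever enter the window. It remains to bound the negative part of the integrand.

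A level that contributes to it has $\dot E_j\le k$. By (12) and (10) it satisfies $\Lambda+q\lesssim k^{-3/10}$ and $\dot E_j\ge-Ck^{7/5}$. It thus suffices to show that, for each $t$, the window contains $O(k^{2/5})$ such levels.

For such a level $\|\chi g\|\gtrsim1$, while $\|\mathcal D\chi g\|\lesssim k^{-3/10}$. Hence one of the finitely many functions $Y_0$ has norm $\gtrsim1$ on $|\theta|\le Ck^{-3/10}$. By (7), it has norm $\gtrsim1$ on
$$Z=Z(Ck^{-3/10},Ck^{-3/10})$$
if $C$ is large. By (8), $|Z|\lesssim k^{-3/5}$. We may use $\kappa$ in place of each individual wavenumber, because they differ by $O(h)$.

Rellich's identity for a combination $\sum\gamma_j\psi_j$ from the window gives $\|\sum\gamma_jg_j\|\lesssim\|\gamma\|$. By duality, $\sum_j|Y_0^{(j)}(\theta)|^2\lesssim k$ for each $\theta$. Integrating over $Z$ bounds the number of these levels by $Ck|Z|\lesssim k^{2/5}$. ∎

## III. Eigenstates

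### A. Localization measure

We first show that $\Lambda$ detects concentration on the channel.

**Lemma 6.** *If $k\to\infty$ and $\Lambda\to0$ along a sequence of eigenfunctions of a fixed admissible triangle, then all its semiclassical measures are supported in $\mathcal C$.*

*Proof.* Extended by zero, $\psi$ satisfies $(h^2\Delta+1)\psi=-hg\,\delta_{\partial T}$. Since $\|g\|$ and $\|h\nabla\psi\|$ are bounded, each semiclassical measure is a probability measure on $\overline T\times S^1$.

The function $\psi$ is the sum of the outgoing waves radiated by the three sides. Let $r$ be the distance from the line of a side. The wave radiated by that side is a constant multiple of
$$(1+h^2\partial_u^2)^{-1/2}\exp\big[ikr(1+h^2\partial_u^2)^{1/2}\big]g .$$
Near a direction transversal to the side, this Fourier multiplier is bounded and transports mass along straight lines. Consider a line transversal to all sides. The measure vanishes near it if $g$ tends to zero microlocally at each point where it meets a side, at the frequency $\omega\cdot\tau_i$.

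By (10), $q\to0$. Since also $\Lambda\to0$, the function $g$ tends to zero at all frequencies except $\pm\cos A_i$. This excludes every direction that is neither a Fagnano direction nor parallel to a side.

For a direction parallel to $S_i$, reflect $\psi$ oddly across $S_i$. The four sides of the resulting kite are transversal to this direction. On each of them $D\ne0$, since $T$ is scalene. The reflected function therefore has no mass in this direction. Neither has $\psi$, because restriction to a half-plane commutes with cutoffs in the tangential momentum.

Finally, take a Fagnano direction $e_y$. The outer side radiates nothing in this direction. By (6) and (7), all the $Y_p$ agree up to $o(1)$. Each $Y_p$ is microlocally supported on the lines meeting $\Sigma_p$. The lines of direction $e_y$ that meet every $\Sigma_p$ are exactly those with $|s|\le\ell$. Hence $\Sigma_0$ and $\Sigma_1$ radiate nothing along the other lines. ∎

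### B. Coupling to the channel

Unfold $\psi$ to the corridor, where it is $L$-periodic, and define its channel component
$$f(s)=\int_0^L\psi(s,y)e^{-i\kappa y}dy,\qquad|s|\le\ell .$$
It satisfies
$$f''+\lambda f=0,\qquad\lambda=k^2-\kappa^2. \tag{14}$$
The physical argument of [5] predicts Dirichlet conditions at $s=\pm\ell$, produced by diffraction in a layer of width $k^{-1/2}$. We prove an averaged form of this prediction.

**Lemma 7.** *In every group with $\lambda=O(1)$,*
$$\sum_j\big(|f_j(\ell)|^2+|f_j(-\ell)|^2\big)\lesssim k^{103/200}.$$

*Proof.* The two edges are treated alike. Put $r=s-\ell\ge0$ and $\sigma=k^{-99/200}$. Let $\beta(r)$ be $\sin(\sqrt\lambda\,r)/\sqrt\lambda$, cut off smoothly between $r=\sigma$ and $r=2\sigma$. Define polynomials $e_p(y)$ by
$$e_0=1,\qquad e_p''-2i\kappa e_p'=-e_{p-1},\qquad e_p(0)=0\quad(p\ge1).$$
They and their derivatives are $O(k^{-p})$ for bounded $y$. Set
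$$\Phi=e^{-i\kappa y}\sum_{p=0}^Pe_p(y)(\partial_r^2+\lambda)^p\beta(r).$$
The sum telescopes under $\Delta+k^2$, leaving an error $O((k\sigma^2)^{-P}\sigma^{-1})$. As $k\sigma^2=k^{1/100}$, this is $O(k^{-5})$ for a large fixed $P$. At $r=0$ we have $\Phi=0$ and $\partial_r\Phi=e^{-i\kappa y}$.

Apply Green's formula on the part $0<r<2\sigma$ of the corridor between consecutive images of $v_3$. The edge $r=0$ contributes $f(\ell)$. The only other contribution is $k\int\Phi g\,du$, taken over two segments of outer sides, of length $O(\sigma)$, that issue from these images.

On each segment $\Phi=e^{i\kappa\xi u}\Phi_0(u)$, where $u$ is the distance from the vertex and
$$|\Phi_0|\lesssim u,\qquad|\Phi_0^{(p)}|\lesssim\sigma^{1-p}.$$
Because the side is outer, $\xi^2\ne\cos^2A_i$. The function $\Theta=\Phi/(\xi^2-\cos^2A_i)$ therefore satisfies $\mathcal D\Theta=\Phi+O(h)$ and $\|\Theta\|\lesssim\sigma^{3/2}$. Integration by parts gives
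$$k\int\Phi g\,du=k\int\Theta z\,du+O(\sigma^{1/2}).$$

Within a group, and apart from a constant phase on each segment, $\Theta$ varies by $O(\eta_*\sigma^{3/2})$ in $L^2$. The dual form of Lemma 4 now yields
$$\sum_j|f_j(\ell)|^2\lesssim k^2\sigma^3(1+N\eta_*^2)+N\sigma\lesssim k^{103/200}.\qquad∎$$

The gain is that $k^{103/200}$ is smaller than the permitted group size $N=k^{110/200}$.

### C. Superscarred states

We now complete the proof of the Theorem. Its first assertion is Lemma 1.

Fix a nonzero real $\chi_1\in C_c^\infty(0,1)$. Fold the wave $\chi_1(s/\ell)e^{i\kappa y}$ from the six triangles of the corridor back to $T$, with alternating signs. The resulting function $\Psi$ is smooth and vanishes on $\partial T$.

The contributions of $T^p$ and $T^{p+3}$ have disjoint supports, and contributions with different directions are asymptotically orthogonal. Thus $\|\Psi\|\asymp1$ and $\|(\Delta+\kappa^2)\Psi\|\lesssim1$. Choose $R$, independent of $m$ and $t$, so that the levels in the window $|E_j-\kappa^2|\le R$ carry at least three quarters of $\|\Psi\|^2$.

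Call a level in this window *fast* if $\dot E_j\ge k^{2-1/200}$. We claim that
$$\int\sum_{j\ \mathrm{fast}}|\langle\psi_j,\Psi\rangle|^2dt\lesssim k^{-1/200}. \tag{15}$$
Let $\lambda_n(t)=(\pi n/2\ell)^2$ be the Dirichlet eigenvalues of (14), of which boundedly many are relevant. Put $W=k^{-1/100}$.

First consider the fast levels with $|E_j-\kappa^2-\lambda_n|\le W$ for some $n$. Their overlaps with $\Psi$ are bounded. By Lemma 5, their number has integral
$$\lesssim\frac{k^2W+k^{9/5}}{k^{2-1/200}}\lesssim k^{-1/200}.$$

For the other fast levels, solving (14) with its boundary values gives
$$|\langle\psi_j,\Psi\rangle|=\Big|\int\chi_1(s/\ell)f_j(s)\,ds\Big|\lesssim W^{-1}\big(|f_j(\ell)|+|f_j(-\ell)|\big).$$
Let $n(E)$ be the number of crossings at the energy $E$. By the area formula and Lemma 5, its integral over the window is $O(k^2)$. The crossings at $E$ can be divided into $O(k^{29/20}+n(E)/N)$ groups, and $k^{29/20}=k^2/N$. Changing variables from $t$ to $E$ and applying Lemma 7, we obtain
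$$\int\sum_{j\ \mathrm{fast}}|f_j(\pm\ell)|^2dt\lesssim\frac1{k^{2-1/200}}\cdot\frac{k^2}N\cdot k^{103/200}=k^{-3/100}.$$
Multiplication by $W^{-2}$ gives $k^{-1/100}$. This proves (15).

By Markov's inequality, outside a set of $t$ of measure $O(m^{-1/200})$ the fast levels carry less than half of $\|\Psi\|^2$. The window must then contain a level that is not fast. By (12), its eigenfunction satisfies
$$\Lambda^2\le Cm^{-1/200}. \tag{16}$$

Let $\mathcal B_m$ be the measurable set of triangles having no eigenfunction in the window that satisfies (16). Our bound is uniform in the starting point of the flow $T_t$, and the flow maps are local diffeomorphisms. By Fubini's theorem, $\mathcal B_m$ has measure $O(m^{-1/200})$ in a neighbourhood of each admissible triangle. Consequently
$$\sum_m\frac{\mathbf 1_{\mathcal B_m}(T)}m<\infty$$
for almost every $T$ in that neighbourhood.

By Kronecker's lemma, the integers $m$ with $T\in\mathcal B_m$ have density zero. For the remaining $m$ choose an eigenfunction satisfying (16), and apply Lemma 6. Countably many neighbourhoods cover the admissible set, and the conclusion is invariant under similarities. The Theorem follows. ∎

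## IV. Discussion and conclusions

Generic triangles can have exact eigenstates that remain confined to a periodic channel at arbitrarily high energy. For almost every admissible triangle, at least $(1-o(1))L\sqrt E/2\pi$ levels below $E$ are of this kind. These states violate quantum unique ergodicity and the random wave model.

The concentration is visible in configuration space. The channel covers at most the fraction $8\sin A_1\sin A_2\cos A_3$ of the table, which tends to zero as $A_3\to\pi/2$. Since the theorem holds almost everywhere in an open set, it holds for triangles whose angles obey no rational relation except that they sum to $\pi$. Irrationality of the angles therefore does not remove the superscars.

The velocity law (12) holds without any exceptional set of triangles. Along the chosen deformation, the normalized velocity of a high level tends to zero precisely when its localization measure $\Lambda$ does. This takes the place of the exact monotonicity available in the stadium [10, 12].

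Several questions remain open. The superscars found here have zero density in the spectrum, so they are compatible with the GOE statistics reported in [1]. The particular triangles studied there are obtuse or right and lie outside our set. We have not shown that individual eigenfunctions acquire the transverse sine profile of [5], and we locate their energies only to within $O(1)$. Other channels and shapes would require a counterpart of identity (3), possibly of higher degree.
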